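\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\begin{document}

\title{Chains of Orbits and the Sard Conjecture\\in Low Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ranks and dimensions in which the sub-Riemannian Sard conjecture holds are
determined. They are rank two in dimension three and rank three in dimension
four. In corank at least two, the conjecture is shown to fail for polynomial
distributions, already on $\mathbb{R}^{4}$.

The strong form of the conjecture in dimension three, which concerns Martinet
surfaces, is disproved in the smooth category. In all the examples, singular
curves run through infinite chains of orbits of vector fields on a
subcartesian space.
\end{abstract}

\noindent\textbf{Contents}

\medskip

1. Introduction

2. Review of orbits and singular curves

3. Characteristic curves

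4. Martinet surfaces

5. Polynomial distributions

6. Distributions of corank one

\section{Introduction}

The problem treated here comes from sub-Riemannian geometry. Let $\Delta$ be a
smooth bracket-generating distribution of rank $m$ on a connected manifold $M$
of dimension $n$, where $2\leq m<n$. The endpoint map sends a horizontal curve
starting at $a\in M$ to its final point. Its critical points are called
singular curves, and we denote the set of its critical values by
$\mathrm{Abn}(a)$. The Sard conjecture asserts that $\mathrm{Abn}(a)$ has
measure zero, \cite[Section 10.2]{montgomery}, \cite[Problem III]{agrachev}.

For $n=3$, non-constant singular curves lie in the Martinet surface, which is
the set where $\Delta$ is not a contact distribution. This set has measure
zero, so the conjecture is true, \cite{BR}. In this dimension the conjecture
has a strong form, which goes back to Zelenko and Zhitomirskii, \cite{ZZ}. It
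asserts that $\mathrm{Abn}(a)$ has zero two-dimensional Hausdorff measure. The
strong form was proved for generic distributions in \cite{ZZ}, for smooth
Martinet surfaces by Belotto da Silva and Rifford, \cite{BR}, and for analytic
distributions by Belotto da Silva, Figalli, Parusi\'{n}ski and Rifford,
\cite{BFPR}.

Belotto da Silva, Parusi\'{n}ski and Rifford proved the Sard conjecture for all
smooth distributions of rank three in dimension four, and for generic
distributions of corank one, \cite{BPR2}. They also proved it for analytic
distributions of corank one whose characteristic foliation is splittable,
\cite{BPR1}. For positive results on Lie groups, see \cite{LLNPR} and the
references given there.

Recently, Lerario, Rizzi and Tiberio disproved the conjecture, \cite{LRT}. They
constructed a $C^{\infty}$ distribution of rank two on $\mathbb{R}^{4}$ whose
endpoint map from the origin has no regular values. Wang and Zelenko then gave
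an equiregular counterexample, \cite{WZ}. To our knowledge, these papers leave
three questions open. Does the conjecture hold for analytic distributions in
dimension four? Does it hold in corank one? Does its strong form hold in
dimension three? We answer all three in the negative.

\begin{description}
\item[Main Theorem] Let $2\leq m<n$.

(a) If $n\geq m+2$, there is a bracket-generating distribution of rank $m$ on
$\mathbb{R}^{n}$, spanned by polynomial vector fields, such that any two
points of $\mathbb{R}^{n}$ are joined by a singular curve.

(b) If $n=m+1\geq5$, there is a smooth distribution of rank $m$ and step two
on $\mathbb{R}^{n}$ such that $\mathrm{Abn}(0)$ has non-empty interior.

(c) There is a smooth distribution of rank two and step four on
$\mathbb{R}^{3}$ such that $\mathrm{Abn}(0)$ is the whole Martinet surface,
and this surface has positive area.
\end{description}

\noindent Parts (a) and (b) cover every pair $(m,n)$ except $(2,3)$ and
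$(3,4)$, where the conjecture is known. Hence, \emph{the Sard conjecture holds
for all smooth distributions of rank $m$ in dimension $n$ if and only if
$(m,n)$ is $(2,3)$ or $(3,4)$.} Part (a) shows that four is the least
dimension in which it fails for analytic distributions. Part (c) shows that
analyticity cannot be dropped from the theorem of \cite{BFPR}.

\'{S}niatycki, \cite{sniatycki}, showed
that an arbitrary subset of a Cartesian space is partitioned into manifolds by
the orbits of any family of its vector fields. Proposition 1 applies this to the singular
set $S$ in which the cotangent lifts of singular curves move. Each orbit of
characteristic vector fields on $S$ projects to a null set. However, a
singular curve may pass from one orbit to another at a singular point of $S$,
and it may do so infinitely often within finite length. We construct spaces
$S$ in which these chains of orbits reach every point that we need.

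The idea of producing an interval of critical values by summing contributions
from infinitely many scales is due to Kupka, \cite{kupka}. It was brought to
endpoint maps in \cite{LRT}, and loops at infinitely many scales are used in
\cite{WZ}. Infinitely branching leaves, like those behind part (b), were
identified as the possible obstacle in corank one in \cite{BPR1}.

In parts (b) and (c), the scales are built into the coefficients by means of
flat functions. Polynomials do not allow this, and part (a) rests on a
different mechanism. There, the size of a loop is set by the current point and
covector, and running through the loop changes both. A suitable sequence of
loops then shrinks at a geometric rate.

\section{Review of orbits and singular curves}

We collect here the definitions and the cited results that are used below.

A subset $S$ of a Cartesian space becomes a subcartesian space when it is
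equipped with the ring of functions that extend locally to smooth functions.
Following \cite{sniatycki}, a derivation of this ring is called a vector field
if translations along its integral curves form a local flow of local
diffeomorphisms of $S$. Two points lie in the same orbit of a family
$\mathcal{F}$ of vector fields if finitely many integral curves of members of
$\mathcal{F}$ lead from one to the other.

\begin{description}
\item[Orbit Theorem] (\cite[Theorem 5]{sniatycki}, together with
\cite{sussmann}.) Every orbit $O$ of $\mathcal{F}$ is a connected immersed
manifold, and the members of $\mathcal{F}$ restrict to smooth vector fields on
$O$. The tangent spaces of $O$ are spanned by the push-forwards of these
fields under finite compositions of their flows.

\item[Nagano's Theorem] (\cite{nagano}.) If $\Delta$ is spanned by analytic
vector fields, then $M$ is partitioned into connected immersed submanifolds
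whose tangent spaces are the values of the Lie algebra generated by these
fields.
\end{description}

A curve $\gamma:[0,1]\rightarrow M$ of class $H^{1}$ is horizontal if
$\dot{\gamma}\in\Delta$ almost everywhere. By uniqueness of solutions of
differential equations, a horizontal curve stays in one of Nagano's
submanifolds. Hence, such an analytic distribution is bracket generating as
soon as any two points are joined by a horizontal curve.

The endpoint map of $\Delta\times T\mathbb{R}^{j}$ on $M\times\mathbb{R}^{j}$
is a product map. Hence, if $\gamma$ is singular for $\Delta$, then
$(\gamma,\eta)$ is singular for $\Delta\times T\mathbb{R}^{j}$ for every
$H^{1}$ curve $\eta$. It therefore suffices to prove part (a) of the Main
Theorem for $m=2$, and part (b) for $m=4$.

\section{Characteristic curves}

From now on $M=\mathbb{R}^{n}$. Let $N$ be either $M$ or $M\times\mathbb{R}$,
and let $\pi:N\rightarrow M$ be the projection. Let $\lambda$ be a smooth
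1-form on $N$ whose value at each point is the pull-back of a non-zero
covector annihilating $\Delta$.

We call a Lipschitz curve $c$ in $N$ \emph{characteristic} if $\pi\circ c$ is
horizontal and $d\lambda(\dot{c},\cdot)=0$ almost everywhere. Two points of
$N$ are \emph{linked} if a characteristic curve joins them. Characteristic
curves can be reversed and concatenated, so this is an equivalence relation.
The following lemma is one half of Hsu's criterion, \cite{hsu}.

\begin{description}
\item[Lemma 1.] The projection of a characteristic curve is a singular curve.
\end{description}

\noindent\textbf{Proof.} Let $\gamma_{s}$ be a variation of $\pi\circ c$
through horizontal curves with the same initial point. Lift it to a variation
$c_{s}$ of $c$ by keeping the last coordinate of $c$ unchanged, if there is
one. Let $\xi$ be the variation field. Since $\lambda(\dot{c}_{s})=0$, we have
\[
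0=\frac{d}{ds}\Big|_{s=0}\int_{c_{s}}\lambda
=\int_{0}^{1}d\lambda(\xi,\dot{c})\,dt+\lambda(\xi(1))=\lambda(\xi(1)).
\]
Hence, a non-zero covector annihilates the image of the differential of the
endpoint map. \hfill$\Box$

\begin{description}
\item[Proposition 1.] Let $S$ be a subset of $N$, and let $\mathcal{F}$ be a
family of vector fields on $S$ whose integral curves are characteristic. Then
$\lambda$ vanishes on every orbit $O$ of $\mathcal{F}$, and $\pi(O)$ has
measure zero.
\end{description}

\noindent\textbf{Proof.} Let $\lambda_{O}$ be the pull-back of $\lambda$ to
the manifold $O$. For $X\in\mathcal{F}$, we have $\lambda_{O}(X)=0$ and
$d\lambda_{O}(X,\cdot)=0$. Hence, the flow of $X$ preserves $\lambda_{O}$. It
follows that $\lambda_{O}$ annihilates all the push-forwards occurring in the
Orbit Theorem, so that $\lambda_{O}=0$. Thus, $\pi|_{O}$ is nowhere a
submersion. A connected immersed submanifold of $N$ is second countable, and
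Sard's theorem applies. \hfill$\Box$

\bigskip

Proposition 1 shows that a single orbit never gives a counterexample. We
therefore consider \emph{chains}. A chain is a sequence of characteristic
curves, each starting where the previous one ends, whose total length is
finite for some complete Riemannian metric on $N$. Its concatenation,
parametrized by arc length and completed by the limit point, is again a
characteristic curve. Hence, the initial point and the limit point of a chain
are linked.

The next lemma will be used to prescribe the limit point.

\begin{description}
\item[Lemma 2.] Let $B_{1},B_{2},\ldots$ be invertible real $k\times k$
matrices such that $B_{j}\rightarrow0$ and
$\sup_{j}\Vert B_{j+1}^{-1}B_{j}\Vert<\infty$. Then every $w\in\mathbb{R}^{k}$
can be written as $w=\sum_{j}B_{j}n_{j}$, where $(n_{j})$ is a bounded
sequence in $\mathbb{Z}^{k}$.
\end{description}

\noindent\textbf{Proof.} Put $w_{1}=w$. Let $n_{j}$ be the componentwise
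integer part of $B_{j}^{-1}w_{j}$, and put $w_{j+1}=w_{j}-B_{j}n_{j}$. Then
$w_{j+1}\in B_{j}[0,1)^{k}$. Hence, $w_{j}\rightarrow0$, and the vectors
$B_{j+1}^{-1}w_{j+1}$ are bounded. \hfill$\Box$

\bigskip

In Sections 5 and 6, the coordinates of $N$ include $x\in\mathbb{R}^{2}$ and
$q,p,y\in\mathbb{R}$, and
\begin{equation}
\lambda=p\,dq-dy-f(x,q,p)\,\mu,\label{form}
\end{equation}
where $\mu$ is a 1-form on the $x$-plane. We write $d_{x}$ for the exterior
derivative in $x$ alone, and we put
\[
S=\{\text{points of }N\text{ at which }d_{x}(f\mu)=0\}.
\]

\begin{description}
\item[Lemma 3.] A Lipschitz curve in $S$ is characteristic if its projection
is horizontal and it satisfies $dq=f_{p}\,\mu$ and $dp=-f_{q}\,\mu$.
\end{description}

\noindent\textbf{Proof.} Since $\mu\wedge\mu=0$, equation (\ref{form}) gives
\[
d\lambda=(dp+f_{q}\,\mu)\wedge(dq-f_{p}\,\mu)-d_{x}(f\mu).
\]
The last term vanishes at the points of $S$, and both factors of the first
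term annihilate the velocity of the curve. \hfill$\Box$

\section{Martinet surfaces}

In this section, we prove part (c) of the Main Theorem. Let
\[
g(t)=\exp(-|t|^{-1/2})\sin(\pi|t|^{-1/2})\quad\text{for }t\neq0,\qquad g(0)=0.
\]
This function is smooth, and its positive zeros are $t_{j}=j^{-2}$, $j\geq1$.
On $N=M=\mathbb{R}^{3}$, with coordinates $(t,u,y)$, let $\Delta$ be the
kernel of
\[
\lambda=dy-\left(\tfrac{1}{3}u^{3}-g(t)^{2}u\right)dt.
\]
It is spanned by $X=\partial_{t}+(\frac{1}{3}u^{3}-g^{2}u)\partial_{y}$ and
$Y=\partial_{u}$. We have
\[
[Y,X]=(u^{2}-g^{2})\,\partial_{y},\qquad[Y,[Y,[Y,X]]]=2\,\partial_{y},
\]
and the brackets of length two and three vanish at the origin. Hence, $\Delta$
has step four, and its Martinet surface is
\[
\Sigma=\{(t,u,y)\mid u=\pm g(t)\}.
\]
It consists of two smooth sheets, which cross along the lines $t=\pm t_{j}$,
$u=0$, and touch along the $y$-axis. In particular, it has positive area.

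\begin{description}
\item[Theorem 1.] Any two points of $\Sigma$ are joined by a singular curve.
In particular, $\mathrm{Abn}(0)=\Sigma$.
\end{description}

\noindent\textbf{Proof.} The form $d\lambda=(u^{2}-g^{2})\,dt\wedge du$
vanishes at the points of $\Sigma$. Hence, every horizontal Lipschitz curve in
$\Sigma$ is characteristic. By lifting an arc of the graph of $g$ or $-g$, we
link every point of $\Sigma$ to a point of the $y$-axis. It remains to link
the origin to $(0,0,w)$ for each $w\in\mathbb{R}$.

Consider the following loop in the $(t,u)$-plane. It runs from the origin
along $u=-|g(t)|$ to $t=t_{j}$, returns along $u=|g(t)|$ to $t=t_{j+1}$, and
continues along $u=-|g(t)|$ to the origin. Over $u=\mp|g|$, a horizontal curve
satisfies $dy=\pm\frac{2}{3}|g|^{3}dt$. Hence, each horizontal lift of the
loop has length at most $Cj^{-2}$, with $C$ independent of $j$, and it
increases $y$ by
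\[
B_{j}=\frac{4}{3}\int_{t_{j+1}}^{t_{j}}|g|^{3}dt
=\frac{8}{3}\int_{j}^{j+1}e^{-3s}\,|\sin\pi s|^{3}\,s^{-3}\,ds.
\]
Shifting $s$ by $1$ shows that $B_{j}\leq8e^{3}B_{j+1}$. Moreover,
$B_{j}\rightarrow0$. By Lemma 2, $w=\sum_{j}n_{j}B_{j}$ with bounded integers
$n_{j}$.

For $j=1,2,\ldots$ in turn, run $|n_{j}|$ times through the lift of the $j$-th
loop, forwards if $n_{j}>0$ and backwards otherwise. The total length is at
most $C\sum_{j}|n_{j}|j^{-2}<\infty$. We obtain a chain from the origin to
$(0,0,w)$, and Lemma 1 completes the proof. \hfill$\Box$

\begin{description}
\item[Remark] Step four is the least possible. If the step is at most three,
then the Martinet surface is smooth and transverse to $\Delta$, and a
non-constant singular curve stays in one leaf of the line field
$\Delta\cap T\Sigma$.
\end{description}

\section{Polynomial distributions}

In this section, we prove part (a) of the Main Theorem. Let $\nu=n-4\geq0$,
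and give $M=\mathbb{R}^{n}$ the coordinates
$(x_{1},x_{2},q,y,y_{1},\ldots,y_{\nu})$. We write
$x=x_{1}+ix_{2}=re^{i\vartheta}$, and we put
\[
K=\mathrm{Im}(x^{12}),\qquad\mu=K\,(x_{1}dx_{2}-x_{2}dx_{1}).
\]
Let $\Delta$ be the distribution of rank two defined by the equations
\begin{equation}
\begin{aligned}
dq&=x_{1}\,\mu,\\
dy&=\left(x_{2}q+\tfrac{1}{2}r^{16}+\tfrac{1}{4}r^{46}\right)\mu,\\
dy_{l}&=r^{30l+46}\,\mu,\qquad l=1,\ldots,\nu.
\end{aligned}\label{pfaff}
\end{equation}
Only even powers of $r$ occur. Hence, the horizontal lifts of
$\partial_{x_{1}}$ and $\partial_{x_{2}}$ are polynomial vector fields
spanning $\Delta$.

Let $N=M\times\mathbb{R}$, with last coordinate $p$. Define $\lambda$ by
equation (\ref{form}), with
\[
f=x_{1}p-x_{2}q-\tfrac{1}{2}r^{16}-\tfrac{1}{4}r^{46}.
\]
This form is a combination of the first two forms defining $\Delta$, with
coefficients $p$ and $-1$. Hence, it has the property required in Section 3.
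If $G(x)$ is homogeneous of degree $k$, then
$d(G\mu)=(k+14)\,GK\,dx_{1}\wedge dx_{2}$. Therefore,
\[
d_{x}(f\mu)=15\,K\,(x_{1}p-x_{2}q-r^{16}-r^{46})\,dx_{1}\wedge dx_{2}.
\]
Thus, $S$ is the union of the twelve hyperplanes $K=0$ and the hypersurface
\begin{equation}
x_{1}p-x_{2}q=r^{16}+r^{46}.\label{hyper}
\end{equation}
By Lemma 3, a Lipschitz curve in $S$ is characteristic if it satisfies
equations (\ref{pfaff}) and $dp=x_{2}\,\mu$.

It is convenient to use the coordinates $(x,v,\mathbf{y})$ on $N$, where
\[
v=p+iq,\qquad y_{0}=2pq-4y,\qquad\mathbf{y}=(y_{0},y_{1},\ldots,y_{\nu}).
\]
Lengths will be measured in the Euclidean metric of these coordinates.
Translations in $\mathbf{y}$ preserve lengths and characteristic curves. The
letters $c$ and $C$ denote positive constants depending only on $\nu$.

We shall use characteristic curves of two kinds. The first kind are
\emph{radial segments}. Along them, $x$ moves on a ray
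$\vartheta\in\frac{\pi}{12}\mathbb{Z}$, on which $K=0$, while $v$ and
$\mathbf{y}$ are constant.

To describe the second kind, let $\psi:\mathbb{R}\rightarrow\mathbb{R}$ be the
inverse of $s\mapsto s+s^{3}$. It is analytic and odd, and $0<\psi^{\prime}\leq1$.
It is concave on $[0,\infty)$, and $\psi(s)\geq s/2$ for $0\leq s\leq1$. Put
\[
\kappa=\sin12\vartheta,\qquad
P=\mathrm{Re}(ve^{i\vartheta})=p\cos\vartheta-q\sin\vartheta,\qquad
\rho=\psi(P),
\]
and consider the system
\begin{equation}
\frac{dv}{d\vartheta}=i\kappa\rho\,e^{-i\vartheta},\qquad
\frac{dy_{l}}{d\vartheta}=\kappa\rho^{2l+4},\quad l=0,\ldots,\nu.
\label{system}
\end{equation}
Its solutions are analytic. Since $|\rho|\leq|v|$, they exist for all
$\vartheta$.

\begin{description}
\item[Lemma 4.] On a compact interval on which $P>0$, a solution of
(\ref{system}), together with $x=\rho^{1/15}e^{i\vartheta}$, is a
characteristic curve.
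\end{description}

\noindent\textbf{Proof.} We have $r^{15}=\rho$ and
$\mu=r^{14}\kappa\,d\vartheta$. Multiplying $P=\rho+\rho^{3}$ by $r$, we obtain
equation (\ref{hyper}), so the curve lies in $S$. The first equation of
(\ref{system}) reads
\[
dq=\kappa\rho\cos\vartheta\,d\vartheta=x_{1}\,\mu,\qquad
dp=\kappa\rho\sin\vartheta\,d\vartheta=x_{2}\,\mu.
\]
For $l\geq1$, the equations for $y_{l}$ in (\ref{pfaff}) and (\ref{system})
coincide. Finally, $y=\frac{1}{2}pq-\frac{1}{4}y_{0}$ and
$\rho P=\rho^{2}+\rho^{4}$ give
\begin{align*}
\frac{dy}{d\vartheta}
&=\tfrac{1}{2}\kappa\rho\,(q\sin\vartheta+p\cos\vartheta)-\tfrac{1}{4}\kappa\rho^{4}\\
&=\kappa\left(\rho q\sin\vartheta+\tfrac{1}{2}\rho P-\tfrac{1}{4}\rho^{4}\right)
=\kappa\left(\rho q\sin\vartheta+\tfrac{1}{2}\rho^{2}+\tfrac{1}{4}\rho^{4}\right).
\end{align*}
This is the second equation of (\ref{pfaff}). \hfill$\Box$

\bigskip

We call these curves \emph{arcs}. A radial segment, an arc and a second radial
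segment form a triangle over the $x$-plane with a vertex at $x=0$. The next
lemma shows that some triangle always decreases $|v|$, and that we may choose
the direction in which it moves $\mathbf{y}$.

\begin{description}
\item[Lemma 5.] Let $v_{0}\neq0$, $R_{0}=|v_{0}|$ and $\varepsilon=\pm1$. There
is a characteristic curve from $(0,v_{0},0)$ to a point $(0,v_{1},\mathbf{y})$
such that
\[
0<|v_{1}|\leq R_{0}-\frac{\psi(R_{0})}{192},\qquad
\frac{1}{6}\left(\frac{\psi(R_{0})}{8}\right)^{2l+4}
\leq\varepsilon y_{l}\leq\frac{1}{6}\,\psi(R_{0})^{2l+4}
\]
for $l=0,\ldots,\nu$. If $R_{0}\leq1$, its length is at most $CR_{0}^{1/15}$.
\end{description}

\noindent\textbf{Proof.} Along a solution of (\ref{system}), write
$ve^{i\vartheta}=Re^{i\phi}$, and denote $d/d\vartheta$ by a prime. Since
$(ve^{i\vartheta})^{\prime}=ive^{i\vartheta}+i\kappa\rho$, we have
\[
R^{\prime}=\kappa\rho\sin\phi,\qquad
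\phi^{\prime}=1+\frac{\kappa\rho\cos\phi}{R},\qquad
P^{\prime}=-R\sin\phi.
\]
The inequality $|\rho|\leq R$ gives $|R^{\prime}|\leq R$ and
$0\leq\phi^{\prime}\leq2$.

The angles $\vartheta_{j}=j\pi/12$ with $(-1)^{j}=\varepsilon$ are spaced
$\pi/6$ apart. Hence, we can choose such a $j$ for which, modulo $2\pi$,
\[
\arg v_{0}+\vartheta_{j}\in
\begin{cases}
[-5\pi/12,\,-\pi/4] & \text{if }\varepsilon=1,\\
[\pi/12,\,\pi/4] & \text{if }\varepsilon=-1.
\end{cases}
\]
Solve (\ref{system}) on $[\vartheta_{j},\vartheta_{j+1}]$, starting from
$v=v_{0}$ and $\mathbf{y}=0$. On this interval $\varepsilon\kappa=|\kappa|$,
and $\int|\kappa|\,d\vartheta=1/6$. The angle $\phi$ is non-decreasing and
grows by at most $\pi/6$, so that $-\varepsilon\phi\in[\pi/12,5\pi/12]$
throughout. Since $\sin(\pi/12)>1/4$, it follows that
\[
\cos\phi>\tfrac{1}{4},\qquad-\varepsilon\sin\phi>\tfrac{1}{4}.
\]
In particular, $P>0$ and $R^{\prime}\leq-\frac{1}{4}|\kappa|\rho$. Together
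with $|R^{\prime}|\leq R$, this gives $R_{0}/2\leq R\leq R_{0}$. Hence,
$R_{0}/8\leq P\leq R_{0}$. By concavity of $\psi$,
\[
\psi(R_{0})/8\leq\rho\leq\psi(R_{0}).
\]
Integrating $R^{\prime}$ and $y_{l}^{\prime}$, we obtain the stated
inequalities.

By Lemma 4, the solution defines an arc from the ray
$\vartheta=\vartheta_{j}$ to the ray $\vartheta=\vartheta_{j+1}$. We join both
of its ends to $x=0$ by radial segments, which change neither $v$ nor
$\mathbf{y}$.

Suppose that $R_{0}\leq1$. Then $r\leq R_{0}^{1/15}$ along the whole curve.
Along the arc, $\rho\geq R_{0}/16$ and
$|\rho^{\prime}|\leq|P^{\prime}|\leq R_{0}$. Hence,
$|r^{\prime}|=r|\rho^{\prime}|/(15\rho)\leq2r$. Moreover, $|v^{\prime}|$ and
all $|y_{l}^{\prime}|$ are at most $R_{0}$. This gives the bound on the length.
\hfill$\Box$

\begin{description}
\item[Lemma 6.] For every $v\neq0$ and $\varepsilon=\pm1$, there is a chain
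from $(0,v,0)$ to a point $(0,0,\mathbf{y})$. If $|v|\leq1$, it can be chosen
to have length at most $C|v|^{1/15}$ and to satisfy
\[
c|v|^{2l+4}\leq\varepsilon y_{l}\leq C|v|^{2l+4},\qquad l=0,\ldots,\nu.
\]
\end{description}

\noindent\textbf{Proof.} Apply Lemma 5 repeatedly with the same $\varepsilon$,
translating each curve in $\mathbf{y}$ so that it starts where the previous
one ends. While $|v|\geq1$, each step decreases $|v|$ by at least
$\psi(1)/192$. Hence, $|v|\leq1$ after finitely many steps. From then on, each
step multiplies $|v|$ by at most $383/384$.

The lengths and the increments of $y_{l}$ are therefore dominated by geometric
series, which gives convergence and the upper bounds. All increments of
$\varepsilon y_{l}$ are positive, so the first one gives the lower bound.
\hfill$\Box$

\begin{description}
\item[Proposition 2.] Any two points of $N$ with $x=0$ are linked.
\end{description}

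\noindent\textbf{Proof.} By Lemma 6 and invariance under translations in
$\mathbf{y}$, it suffices to link $(0,0,0)$ to $(0,0,w)$ for each
$w\in\mathbb{R}^{\nu+1}$.

Let $0<\delta\leq1$, and consider the two curves given by Lemma 6 for
$v=\delta$. Run backwards through the one with $\varepsilon=-1$, and then
forwards through the one with $\varepsilon=1$. After a translation, we obtain
a characteristic curve of length at most $C\delta^{1/15}$ from $(0,0,0)$ to a
point $(0,0,w(\delta))$, where
\[
w_{l}(\delta)=a_{l}(\delta)\,\delta^{2l+4},\qquad c\leq a_{l}(\delta)\leq C.
\]

For $0<\tau<1$ and $j\geq1$, let $B_{j}$ be the matrix with columns
$w(\tau^{j}),\ldots,w(\tau^{j+\nu})$. Then $B_{j}=D^{j}A_{j}$, where $D$ is
the diagonal matrix with entries $\tau^{2l+4}$, and
\[
(A_{j})_{ls}=a_{l}(\tau^{j+s})\,\tau^{(2l+4)s},\qquad0\leq l,s\leq\nu.
\]
In the expansion of $\det A_{j}$, the term of a permutation $\sigma$ contains
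$\tau$ to the power $\sum_{l}(2l+4)\sigma(l)$. By the rearrangement
inequality, this integer attains its minimum $E$ only for $\sigma(l)=\nu-l$.
Hence,
\[
|\det A_{j}|\geq\tau^{E}\left(c^{\nu+1}-(\nu+1)!\,C^{\nu+1}\tau\right).
\]
Fix $\tau$ so small that the right-hand side is positive. Then $A_{j}$ and
$A_{j}^{-1}$ are bounded independently of $j$. Therefore,
$B_{j}\rightarrow0$, and the matrices
$B_{j+1}^{-1}B_{j}=A_{j+1}^{-1}D^{-1}A_{j}$ are bounded.

By Lemma 2, $w=\sum_{j}B_{j}n_{j}$ with bounded $n_{j}\in\mathbb{Z}^{\nu+1}$.
The displacement $B_{j}n_{j}$ is produced by running through a bounded number
of translates of the curves above, forwards or backwards. Each of them has
length at most $C\tau^{j/15}$. Doing this for $j=1,2,\ldots$, we obtain a
chain from $(0,0,0)$ to $(0,0,w)$. \hfill$\Box$

\begin{description}
\item[Theorem 2.] The distribution (\ref{pfaff}) is bracket generating, and
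any two points of $\mathbb{R}^{n}$ are joined by a singular curve. Thus, its
endpoint map has no regular values, whatever the initial point.
\end{description}

\noindent\textbf{Proof.} We show that every point of $M$ is the projection of
a point of $N$ which is linked to the set $x=0$.

If $K(x)=0$, we take any $p$ and use a radial segment. If $K(x)\neq0$, then
$x_{1}\neq0$, and we can solve equation (\ref{hyper}) for $p$. At the
resulting point, $P>0$ and $\rho=r^{15}$, so the point lies on an arc. Follow
this arc with increasing $\vartheta$.

If $P$ stays positive up to and including the next multiple of $\pi/12$, we
finish with a radial segment. Otherwise, $P$ has a first zero. Since $P$ is
analytic and not identically zero, it is monotone just before this zero.
Hence, $r=\psi(P)^{1/15}$ tends to $0$ with finite variation, and the arc
reaches $x=0$ with finite length.

By Proposition 2, any two points of $M$ are therefore projections of linked
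points. By Lemma 1, they are joined by a singular curve. In particular, they
are joined by a horizontal curve, and Nagano's Theorem shows that $\Delta$ is
bracket generating. \hfill$\Box$

\begin{description}
\item[Remark] The term $\frac{1}{4}r^{46}$ is essential to the argument.
Without it, $\lambda$ would be weighted homogeneous, and $y_{0}$ would be
constant along radial segments and arcs. Our chains would then stay in a
hypersurface of $S$.
\end{description}

\section{Distributions of corank one}

In this section, we prove part (b) of the Main Theorem. Let
$N=M=\mathbb{R}^{5}$, with coordinates $x=(t,u)$ and $q,p,y$.

Let $I_{j}=[(j+1)^{-2},j^{-2}]$ for $j\geq1$. Choose a non-negative smooth
function supported in the interior of $[0,1]$, with integral $1$. Let
$\beta_{j}$ be its affine rescaling to $I_{j}$, normalized to have integral
$1$. Put
\[
b_{i}=\sum_{j\equiv i\ (\mathrm{mod}\ 3)}2^{-j}\beta_{j},\qquad i=1,2,3.
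\]
Let $\chi$ be a smooth function equal to $0$ on $(-\infty,-1]$ and to $1$ on
$[1,\infty)$. Define $\lambda$ by equation (\ref{form}), with $\mu=dt$ and
\[
f=\chi(u/t)\left(b_{1}(t)\,p-b_{2}(t)\,q-b_{3}(t)\right)\quad\text{for }t>0,
\qquad f=0\quad\text{for }t\leq0.
\]
For $t\in I_{j}$, each derivative of $\chi(u/t)\beta_{j}(t)$ is bounded by a
constant times a power of $j$. Because of the factor $2^{-j}$, all derivatives
of $f$ tend to zero locally uniformly as $t\rightarrow0$. Hence, $f$ is
smooth.

Let $\Delta=\ker\lambda$. It contains $\partial_{p}$ and
$\partial_{q}+p\,\partial_{y}$, whose bracket is $\partial_{y}$. Hence,
$\Delta$ has rank four and step two. Let $T$ be the open triangle
$\{(t,u)\mid|u|<t<1\}$.

\begin{description}
\item[Theorem 3.] Any two points of
$(\mathbb{R}^{2}\setminus T)\times\mathbb{R}^{3}$ are joined by a singular
curve. In particular, $\mathrm{Abn}(0)$ has non-empty interior.
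\end{description}

\noindent\textbf{Proof.} Let $T_{j}$ be the open trapezoid given by $|u|<t$
and $(j+1)^{-2}<t<j^{-2}$. The form $d_{x}(f\mu)=f_{u}\,du\wedge dt$ vanishes
outside the union of the sets $T_{j}\times\mathbb{R}^{3}$. By Lemma 3, a
polygonal path in the $x$-plane which avoids all $T_{j}$ lifts to a
characteristic curve by means of the equations
\[
dq=\chi\,b_{1}\,dt,\qquad dp=\chi\,b_{2}\,dt,\qquad
dy=\chi\,(b_{2}q+b_{3})\,dt.
\]
Here the last equation expresses the condition $\lambda=0$, and the right-hand
sides are understood to vanish for $t\leq0$. These equations are affine in
$(q,p,y)$, so the lift exists for every initial value. Every point of
$\mathbb{R}^{2}\setminus T$ is joined to the origin by such a path. Hence, it
suffices to link any two points with $x=0$.

Consider the loop that runs from the origin along $u=-t$ to $t=(j+1)^{-2}$,
goes up to the line $u=t$, follows this line to $t=j^{-2}$, goes down to
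$u=-t$, and returns along $u=-t$ to the origin. It avoids all the trapezoids.
We have $\chi=0$ on $u=-t$, and $dt=0$ on the vertical sides. Hence, only the
side $u=t$ contributes, and the lift of the loop changes $(q,p,y)$ by
\[
(2^{-j},0,0),\qquad(0,\,2^{-j},\,2^{-j}q),\qquad(0,0,2^{-j})
\]
for $j\equiv1,2,3\pmod 3$, respectively. The reversed loop has the opposite
effect. The length of the lift is at most $Cj^{-2}$ in the first and third
cases, and at most $C(1+|q|)j^{-2}$ in the second, where $C$ is an absolute
constant.

Apply Lemma 2 to the numbers $2^{-j}$, with $j$ in one residue class at a
time. A chain of loops with $j\equiv1$ moves $q$ to any prescribed value. A
chain with $j\equiv2$ then moves $p$ to any prescribed value and leaves $q$
fixed. Finally, a chain with $j\equiv3$ moves $y$ to any prescribed value and
leaves $q$ and $p$ fixed. Lemma 1 completes the proof. \hfill$\Box$

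\bigskip

Theorems 1, 2 and 3, together with the observation on products in Section 2,
prove the Main Theorem.

\begin{description}
\item[Remark] The distribution of Theorem 3 is not analytic, and we do not
know whether the Sard conjecture holds for analytic distributions of rank four
in dimension five. We make no claim about the version of the conjecture in
which only length-minimizing singular curves are allowed.
\end{description}

\end{document}
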